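\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\GA}{\mathrm{GA}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Hirsch foliations and the realization of pseudogroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Haefliger's realization problem asks which pseudogroups are the holonomy pseudogroups of foliations on closed manifolds. First, we give a necessary and sufficient condition, valid in every codimension: some foliated manifold, which may be open, has a continuous leafwise self-map with relatively compact image and the right action on components. The closed manifold is obtained by a general form of Hirsch's construction.

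Then we realize every pseudogroup with Hausdorff space of germs and contractible Rips complexes. In particular, compact generation is sufficient when the orbits are uniformly Gromov hyperbolic.

Finally, we decide exactly which finitely generated dense subgroups of the affine group, with multiplier group of rank two, are holonomy groups of Lie foliations.
\end{abstract}

\maketitle

\section{Introduction}

The doubling map of the circle is not invertible, but Hirsch \cite{Hir} found a way to make such a map the holonomy of a foliation on a closed $3$-manifold. One thickens the map to an embedding of a solid torus into itself, removes the image, and identifies the two boundary tori by the embedding. The result is the space of wandering orbits of a solenoid attractor, foliated by the projections of the stable manifolds.

This idea has been developed in several directions.
\begin{itemize}
\item Bi\'s, Hurder and Shive \cite{BHS} applied it to covering maps in higher dimension, and obtained foliations with new kinds of exceptional minimal sets.
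\item Hector, Matsumoto and Meigniez \cite{HMM} built a Lie foliation whose leaves, like those of Hirsch, have a Cantor set of ends.
\item Yu \cite{Yu} studied the affine Hirsch foliations, which realize the map $z^n$ by means of an $n$-braid. He asked which $3$-manifolds carry them, and proved that a closed orientable $3$-manifold carries at most two up to isotopy.
\end{itemize}

Each of these constructions puts a prescribed transverse dynamics on a closed manifold. We ask how far this can go. A pseudogroup $\cH$ of local diffeomorphisms of a manifold $T$ is called \emph{realizable} if it is equivalent to the holonomy pseudogroup of a foliation on a closed manifold, of any dimension. Haefliger observed that a realizable pseudogroup has a finiteness property, called \emph{compact generation}, and raised the following question (see \cite{Ha3}).

\begin{question}\label{q.main}
Which pseudogroups are realizable? When is compact generation sufficient?
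\end{question}

The closest earlier results are the following.
\begin{itemize}
\item In dimension one, Meigniez realized all taut compactly generated pseudogroups, which include the minimal ones \cite{Me4}. He also found a compactly generated pseudogroup, with a closed orbit, which is not realizable \cite{Me3}.
\item Haefliger \cite{Ha2} realized the finitely generated dense subgroups of simply connected nilpotent Lie groups. For solvable Lie groups, Meigniez \cite{Me1,Me2} realized subgroups containing a suitable polycyclic subgroup.
\end{itemize}

Our main theorem says that Hirsch's construction accounts for all realizable pseudogroups. An \emph{$\cH$-foliation} on a manifold $W$ is given by local submersions to $T$, called distinguished maps, whose transition maps lie in $\cH$. The germs of distinguished maps with value $t\in T$ form a manifold $W_t$, which covers a union of leaves. A continuous map $\varphi:W\to W$ is an \emph{$\cH$-map} if it pulls distinguished maps back to distinguished maps. It then acts on each $W_t$. We call $\varphi$ \emph{connecting} if, for every $t$, the components of $W_t$ form exactly one class for the equivalence relation generated by $c\sim\varphi(c)$. This is automatic when every $W_t$ is nonempty and connected.

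\begin{theorem}\label{t.main}
A pseudogroup $\cH$ is realizable if and only if some $\cH$-foliated manifold $W$, not necessarily compact, has a connecting $\cH$-map $\varphi:W\to W$ with relatively compact image. In this case $\cH$ is realized on the space of wandering orbits of an attractor.
\end{theorem}

The necessity is immediate, by taking $W$ closed and $\varphi$ the identity. The content is the sufficiency. The map $\varphi$ need not be smooth, injective or homotopic to the identity, and there is no transversality condition at infinity. So Question \ref{q.main} becomes a question of homotopy theory. The case $W=S^1$, $\varphi(z)=z^n$ is that of the affine Hirsch foliations.

One would like a hypothesis that can be read from $\cH$ itself. Compact generation says that the Rips complexes of the orbits, with respect to some relatively compact set of germs, are connected (Definition \ref{d.rips}). It is enough to replace ``connected'' by ``contractible''.

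\begin{theorem}\label{t.rips}
Let $\cH$ be a pseudogroup whose space of germs is Hausdorff. If all Rips complexes of some relatively compact system of $\cH$ are contractible, then $\cH$ is realizable.
\end{theorem}

The Hausdorff condition holds for all analytic pseudogroups and all pseudogroups of isometries. The orbits of Hirsch's pseudogroup are quasi-isometric to trees, so the next statement is a broad extension of his example.

\begin{corollary}\label{c.hyp}
Let $\cH$ be a compactly generated pseudogroup, of any dimension, whose space of germs is Hausdorff. If its Cayley graphs are $\delta$-hyperbolic for a common $\delta$, then $\cH$ is realizable.
\end{corollary}

Next we return to affine holonomy. Let $\GA$ be the group of maps $x\mapsto\lambda x+c$ with $\lambda>0$. It acts simply transitively on the upper half-plane $\HH$. A subgroup $\Gamma\subset\GA$ is the holonomy group of a Lie $\GA$-foliation on a closed manifold exactly when the pseudogroup it generates on $\HH$ is realizable. We then call $\Gamma$ realizable. If $\Gamma$ is finitely generated and dense, its group of multipliers $Q=\lambda(\Gamma)$ has rank at least two. In the first case the answer is complete, and it is arithmetic.

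\begin{theorem}\label{t.affine}
Let $\Gamma\subset\GA$ be finitely generated and dense, with $Q$ of rank two. Then $\Gamma$ is realizable if and only if $Q$ contains algebraic integers $u$ and $w$ with $u>1>w$.
\end{theorem}

The condition is sufficient in every rank. We do not decide the groups of rank at least three which fail it. Theorem \ref{t.affine} shows that connected Rips complexes are not enough in Theorem \ref{t.rips}, even for minimal pseudogroups. By \cite{Me4}, dimension two is the lowest in which this can happen.

\begin{corollary}\label{c.example}
The pseudogroup generated on $\HH$ by $z+1$, $2z$ and $3z$ is minimal and compactly generated, but not realizable.
\end{corollary}

Gaining compactness by passing to a mapping torus, as we do in Section \ref{s.main}, is an idea that goes back to Mather \cite{Ma}; compare also \cite{CG}. Other borrowed ideas are credited where they are used.

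\section{Preliminaries}

Manifolds are smooth, Hausdorff and second countable. Let $\cH$ be a pseudogroup of smooth local diffeomorphisms of a $q$-manifold $T$. Let $\cG$ be its groupoid of germs, with the sheaf topology.

\begin{definition}
An \emph{$\cH$-space} is a space $Z$ together with:
\begin{enumerate}
\item a surjective local homeomorphism $\wh Z\to Z$ and a continuous map $d:\wh Z\to T$;
\item a continuous free action of $\cG$ on $\wh Z$, whose orbits are the fibres of $\wh Z\to Z$. Here $g\hat z$ is defined when $d(\hat z)$ is the source of $g$, and $d(g\hat z)$ is the target of $g$.
\end{enumerate}
We put $Z_t=d^{-1}(t)$. An \emph{$\cH$-map} $Z\to Z'$ is a continuous equivariant map $\wh Z\to\wh Z'$ commuting with $d$.
\end{definition}

An $\cH$-foliated manifold $W$ is an $\cH$-space for which $d$ is a smooth submersion. Then $\wh W$ is the space of germs of distinguished maps, and the definitions agree with those of the introduction. We use two standard facts.
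\begin{itemize}
\item The natural morphism from the holonomy pseudogroup of $W$ to $\cH$ is an equivalence exactly when every $W_t$ is nonempty and connected. So $\cH$ is realizable exactly when there is a closed $W$ with this property.
\item If an $\cH$-map to $W$ is deformed along the leaves, it remains an $\cH$-map, by continuation of distinguished germs. Its effect on the components of the fibres does not change.
\end{itemize}

Suppose that $\cH$ is generated by a group $\Gamma$ acting freely on $T$. Then an $\cH$-space is a regular covering with group $\Gamma$, together with an equivariant map to $T$.

\begin{definition}\label{d.rips}
A \emph{relatively compact system} consists of an open set $U\subset T$ and an open, relatively compact set $S\subset\cG$ of germs with source and target in $U$. We require that $S=S^{-1}$ and that $S$ contains the units of $U$.

For $t\in T$, the \emph{Rips complex} $R_t(S)$ has as vertices the germs with source $t$ and target in $U$. A finite set of vertices spans a simplex if $g'g^{-1}\in S$ for all its members $g,g'$. The $1$-skeleton is the \emph{Cayley graph} at $t$. The pseudogroup is \emph{compactly generated} if, for some such system, every $R_t(S)$ is nonempty and connected.
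\end{definition}

The next lemma is a form of Haefliger's graph construction \cite{Ha1}.

\begin{lemma}\label{l.graph}
Let $X$ be a compact, metrizable, finite-dimensional $\cH$-space. Then there is an $\cH$-map which embeds $X$ in an $\cH$-foliated manifold.
\end{lemma}

\begin{proof}
Embed $X$ in some $\R^n$. Cover it by finitely many compact sets $C_i$, near each of which $\wh X$ has a section. The sections give maps $f_i:C_i\to T$, and transition germs $\gamma_{ij}(x)$ from $f_j(x)$ to $f_i(x)$. Let $G_i\subset\R^n\times T$ be the graph of $f_i$, and let $G_{ij}$ be the part of $G_j$ over $C_i\cap C_j$.

A section of a sheaf over a compact subset of a manifold extends to a neighbourhood, uniquely as a germ. Apply this to $\gamma_{ij}$ on $G_{ij}$. We get a map $\theta_{ij}$, defined near $G_{ij}$ and locally of the form $(x,t)\mapsto(x,h(t))$ with $h\in\cH$. By uniqueness, the cocycle identities hold near the corresponding compact sets.

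Let $O_i$ be the $\epsilon$-neighbourhood of $G_i$. For small $\epsilon$, whenever points of $O_i$, $O_j$, $O_k$ have the same coordinate $x$, the relevant maps $\theta$ are defined at these points and satisfy the cocycle identities. So identifying $p\in O_j$ with $p'\in O_i$, when they have the same $x$ and $p'=\theta_{ij}(p)$, is an equivalence relation. It is open and its graph is closed. The quotient is therefore a Hausdorff manifold, foliated by the projections to $T$. The graphs $G_i$ give the embedding of $X$.
\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.main}

Let $\varphi:W\to W$ be as in the theorem. First we thicken it to an embedding.

\begin{lemma}\label{l.embed}
After replacing $W$ by the total space of a vector bundle over $W$, the following holds for large $N$. The manifold $V=W\times\R^N$, with the foliation pulled back from $W$, has a connecting $\cH$-map $\psi:V\to V$ which is a smooth open embedding with relatively compact image.
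\end{lemma}

\begin{proof}
Let $T\cF$ be the tangent bundle of the foliation. Replace $W$ by the total space of a bundle $E$ with $T\cF\oplus E$ trivial. Replace $\varphi$ by the composite of the projection, $\varphi$ and the zero section. The hypotheses are preserved, and now $T\cF$ is trivial.

In suitable foliated charts, $\varphi$ has the form $(t,y)\mapsto(t,\varphi_2(t,y))$. Smoothing $\varphi_2$ in one chart at a time, we make $\varphi$ smooth by a small deformation along the leaves.

Let $N>2\dim W+1$, and let $j:W\to\R^N$ be a smooth embedding with bounded image. Then $e=(\varphi,j):W\to V$ is an embedding and an $\cH$-map, and its image is relatively compact. In particular $e$ is transverse to the foliation of $V$. Its normal bundle $\nu$ can be taken tangent to the leaves, and
\[
T\cF\oplus\nu\cong\varphi^*T\cF\oplus\R^N .
\]
So $\nu$ is stably trivial, of rank $N>\dim W$. Hence it is trivial.

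The leafwise exponential map restricts to an open embedding on a neighbourhood of the zero section of $\nu$. Take this neighbourhood so thin that its image is relatively compact. Compressing $\nu=W\times\R^N$ radially into it gives $\psi$. The map $\psi$ is a deformation along the leaves of $(w,v)\mapsto e(w)$. So it is an $\cH$-map, and it acts as $\varphi$ on $\pi_0(V_t)=\pi_0(W_t)$.
\end{proof}

Choose a compact codimension zero submanifold $B\subset V$ whose interior contains the closure of $\psi(V)$. The \emph{attractor}
\[
\Lambda=\bigcap_{k\ge0}\psi^k(V)=\bigcap_{k\ge0}\psi^k(B)
\]
is compact, and $\psi^{-1}(\Lambda)=\Lambda=\psi(\Lambda)$. Each orbit of $\psi$ in $V\setminus\Lambda$ meets $B\setminus\psi(B)$ exactly once. Thus the orbit space is the closed manifold
\[
M=\bigl(B\setminus\operatorname{int}\psi(B)\bigr)\big/\bigl(x\sim\psi(x),\ x\in\partial B\bigr),
\]
and $V\setminus\Lambda\to M$ is a surjective local diffeomorphism. Two local inverses of this map differ by a power of $\psi$, which is an $\cH$-map. So the $\cH$-foliation descends to $M$. No transversality of $\partial B$ is needed. We call the result the \emph{Hirsch foliation} of $\psi$.

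\begin{lemma}\label{l.components}
The inclusion $(V\setminus\Lambda)_t\subset V_t$ is a bijection on components.
\end{lemma}

\begin{proof}
Choose a compact set $K\subset W$ and a closed ball $D\subset\R^N$ about $0$ with $\Lambda\subset K\times D$. Any point leaves $K\times D$ if we move it in the $\R^N$ direction. This gives surjectivity.

Now take a path in $V_t$ whose endpoints do not lie over $\Lambda$. Choose $k$ so that they do not lie over $\psi^k(V)$. The preimage of $\psi^k(W\times\{0\})$ in $V_t$ is a submanifold of codimension $N\ge2$, so we may assume that the path misses it.

Multiply the radial vector field of $\R^N$ by a nonnegative compactly supported function on $V$ which equals $1$ on $K\times D$. Transport this field by $\psi^k$, and extend it by zero. Its flow is tangent to the leaves and fixes the endpoints. In finite time it pushes the path off $\psi^k(K\times D)$, which contains $\psi^k(\Lambda)=\Lambda$. This gives injectivity.
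\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
The map $(V\setminus\Lambda)_t\to M_t$ is continuous, surjective and invariant under $\psi$. Since $\psi$ is connecting, Lemma \ref{l.components} shows that $M_t$ is nonempty and connected. So $M$ realizes $\cH$.
\end{proof}

\begin{remark}
Let $\cH$ be generated on $\R$ by $x+1$ and $nx$, and let $W=\R/\Z$ and $\varphi(x)=nx$. Then $W_t$ is the vertex set of the Bass--Serre tree, and $\varphi$ sends each vertex to its parent. So $\varphi$ is connecting. Here one can take $N=2$, the image of $\psi$ is a neighbourhood of a closed $n$-braid, and $M$ carries an affine Hirsch foliation in the sense of \cite{Yu}.
\end{remark}

For group actions we will use the following form of the theorem.

\begin{corollary}\label{c.group}
Let a group $\Gamma$ act freely on $T$. Let $Y$ be a compact Euclidean neighbourhood retract, with a connected regular covering $\wt Y$ of group $\Gamma$. Suppose that there are continuous equivariant maps $D:\wt Y\to T$ and $\Phi:T\times\wt Y\to\wt Y$ with $D\Phi(t,y)=t$. Then the pseudogroup generated by $\Gamma$ is realizable.
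\end{corollary}

\begin{proof}
Let $r:O\to Y$ be a retraction of a connected open subset of a Euclidean space, and let $\wt r:\wt O\to\wt Y$ be the pulled back covering. Put $W=(T\times\wt O)/\Gamma$. Each $W_t=\wt O$ is connected. The $\cH$-map $\varphi(t,y)=(t,\Phi(t,\wt r y))$ takes its values in the compact set $\{(Dy,y):y\in\wt Y\}/\Gamma$. Apply Theorem \ref{t.main}.
\end{proof}

\section{Hirsch foliations and Rips complexes}

In this section $\cG$ is Hausdorff, and $(U,S)$ is a relatively compact system with every $R_t(S)$ contractible. We will build a compact $\cH$-space $X$, and a map $\varphi$ which factors through it.

\subsection{A compact $\cH$-space}

We use the space of measures considered by Tu \cite{Tu}. Let $\Sigma$ be the closure of $S$, and let $\mu$ bound the number of germs of $\Sigma$ with a given source. Let $P$ be the space of probability measures $w$ on $\cG$ such that:
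\begin{itemize}
\item all germs in the support of $w$ have the same source $d(w)$;
\item $g'g^{-1}\in\Sigma$ for all $g,g'$ in the support.
\end{itemize}
We give $P$ the weak topology. Each $w\in P$ has at most $\mu$ atoms, and $R_t(S)$ maps continuously into $d^{-1}(t)$. A germ $\gamma$ acts on $P$ by pushing measures forward under $g\mapsto g\gamma^{-1}$.

This action need not be free, so we add frames. Fix a Riemannian metric on $T$. Each $w$ defines an inner product $\int\langle dg\,\cdot,dg\,\cdot\rangle\,dw(g)$ on $T_{d(w)}T$, and this family is invariant under $\cG$. Let $\wh X$ be the space of pairs $(w,e)$, where $e:T_{d(w)}T\to\R^{q+1}$ is a linear isometric embedding for this inner product. It is a bundle over $P$ with compact connected fibre.

\begin{lemma}\label{l.compact}
The quotient $X=\wh X/\cG$ is a compact, metrizable, finite-dimensional $\cH$-space.
\end{lemma}

\begin{proof}
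A measure close to $w$ has an atom close to a given atom of $w$. Its support is then contained in a fixed compact subset of $\cG$. The two conditions defining $P$ are closed. It follows that $P$ is locally compact and metrizable, and that the action is proper.

A germ fixing $(w,e)$ permutes the atoms of $w$ freely, so it has finite order. Its derivative is the identity, so it is a unit. Thus the action on $\wh X$ is free and proper. Since the units are open in $\cG$, the map $\wh X\to X$ is a local homeomorphism onto a Hausdorff space.

Every orbit in $P$ contains a measure which gives mass at least $1/\mu$ to the units. These measures are supported in $\Sigma$ and form a compact set. So $X$ is compact, and hence metrizable. Finally, the measures in $P$ with exactly $k$ atoms form a subspace of a finite-dimensional manifold, and $k\le\mu$. So $P$, $\wh X$ and $X$ have finite dimension.
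\end{proof}

\subsection{Mapping into the Rips complexes}

The next proof adapts Uspenskij's method for selection theorems \cite{Us}.

\begin{lemma}\label{l.select}
For every $\cH$-foliated manifold $W$, there is a continuous equivariant map $\wh W\to P$ which sends each $W_t$ into $R_t(S)$.
\end{lemma}

\begin{proof}
For $z\in W$, let $R_z$ be the complex whose vertices are the distinguished germs at $z$ with value in $U$. Its simplices are the finite sets whose transition germs lie in $S$. Any $\hat z\in W_t$ over $z$ identifies $R_z$ with $R_t(S)$, by $g\hat z\leftrightarrow g$. So $R_z$ is contractible, and we have to choose a point of $R_z$ continuously in $z$.

Let $K$ be a finite complex. Call a family of maps $u_z:K\to R_z$, indexed by a subset of $W$, \emph{flat} if it is locally of the form
\[
u_z(k)=\sum_j\rho_j(k)\,[f_j]_z ,
\]
with finitely many distinguished maps $f_j$ and continuous functions $\rho_j$ on $K$. Since $U$ and $S$ are open, any map $K\to R_z$ extends to a flat family near $z$. Two flat families which agree at $z$ agree near $z$.

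Let $n=\dim W$. For $i=0,\dots,n$ we construct:
\begin{enumerate}
\item a locally finite family $\{F_\alpha\}_{\alpha\in A_i}$ of closed sets whose interiors cover $W$;
\item for each simplex $\tau$ with at most one vertex in each of $A_0,\dots,A_i$, a flat family $u^\tau$ of maps of $\tau$, indexed by $F_\tau=\bigcap_{\alpha\in\tau}F_\alpha$ and compatible with the families of the faces of $\tau$.
\end{enumerate}
Suppose that this is done up to $i-1$. For $z\in W$, the simplices $\tau$ with $z\in F_\tau$ form a finite complex $K_z$, which is mapped to $R_z$. Extend this map over the cone on $K_z$, and then to a flat family on a neighbourhood $O_z$ of $z$. Shrink $O_z$ so that it meets $F_\tau$ only for $\tau\subset K_z$, and so that the new family restricts to $u^\tau$ on each $O_z\cap F_\tau$. Choose the sets $F_\alpha$, $\alpha\in A_i$, with $F_\alpha\subset O_{z(\alpha)}$. The cone family at $z(\alpha)$ defines $u^{\tau*\alpha}$. This completes the induction.

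Triangulate $W$ so finely that, in the barycentric subdivision, the closed star of the barycentre $b$ of each $i$-simplex lies in some $F_{\alpha(b)}$ with $\alpha(b)\in A_i$. The map $b\mapsto\alpha(b)$ sends each simplex $\sigma$ of the subdivision linearly onto a simplex $\tau$ with $\sigma\subset F_\tau$. For $z\in\sigma$, evaluate $u^\tau_z$ at the image of $z$. These choices agree on faces and give the required map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.rips}]
By Lemmas \ref{l.graph} and \ref{l.compact}, there is an $\cH$-embedding $\iota:X\to W$ into an $\cH$-foliated manifold. Over $\iota(X)$, the frames $e$ give an injective bundle map from the normal bundle of the foliation to the trivial bundle $\R^{q+1}$. After shrinking $W$, it extends to an injective bundle map over $W$.

Let $\wh W\to P$ be given by Lemma \ref{l.select}. It defines a metric on the normal bundle. Make the bundle map isometric for this metric, by polar decomposition. Together the two maps form an $\cH$-map $\kappa:W\to X$.

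Put $\varphi=\iota\kappa$. Its image lies in the compact set $\iota(X)$. The part of $\wh X$ over $R_t(S)$ is nonempty and path connected, and it contains $\kappa(W_t)$. So $W_t$ is nonempty, and $\varphi$ maps it into a single component. Hence $\varphi$ is connecting, and Theorem \ref{t.main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c.hyp}]
Let $(U,S)$ be a system whose Cayley graphs are connected and $\delta$-hyperbolic. Then $(U,S^m)$ is again a relatively compact system. The simplices of $R_t(S^m)$ are the finite sets of diameter at most $m$ in the Cayley graph. By Rips' theorem \cite[III.$\Gamma$.3.23]{BH}, this complex is contractible once $m$ exceeds a constant depending only on $\delta$. Apply Theorem \ref{t.rips}.
\end{proof}

\section{Hirsch foliations and affine groups}

Let $\Gamma\subset\GA$ be finitely generated and dense. Let $A\subset\R$ be its group of translations, which is a nonzero $\Z[Q]$-module. An element acts on $\HH$ by $(x,y)\mapsto(\lambda x+c,\lambda y)$. We write an equivariant map to $\HH$ as $(\xi,e^\eta)$.

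\subsection{Algebraic integers give a realization}

\begin{proposition}\label{p.suff}
If $Q$, of any rank, contains algebraic integers $u>1>w$, then $\Gamma$ is realizable.
\end{proposition}

\begin{proof}
We build the data of Corollary \ref{c.group}. As in \cite{Me1,Me2}, generators are added by gluing along tori.

Let $g_+,g_-\in\Gamma$ have multipliers $u,w$. After a conjugation, $g_+(x)=ux$ and $g_-(x)=wx+c$. Let $a=(u-1)c$ if $c\ne0$; this is the commutator of $g_+$ and $g_-$. If $c=0$, let $a$ be any nonzero element of $A$. Let $\gamma_j(x)=\lambda_jx+c_j$ be finitely many generators of $\Gamma$.

Put $B_0=\Z[u,w]\,a$. Let $B_1\subset A$ be the $\Z[u,w]$-module generated by $a$, the $\lambda_ja$, and the commutators of the $\gamma_j$ with $g_\pm$. Both are free abelian of finite rank, and $c\in\Q B_0$, $c_j\in\Q B_1$. Put $V_i=B_i\otimes\R$, with its evaluation map $\mathrm{ev}:V_i\to\R$, and
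\[
\wt V_i=\Gamma\times_{B_i}V_i,\qquad \xi[\gamma,v]=\gamma(\mathrm{ev}\,v),\qquad \eta[\gamma,v]=\log\lambda(\gamma).
\]
The quotient $\wt V_i/\Gamma$ is a torus.

An element $\theta\in\Gamma$, with $\lambda(\theta)B_i\subset B_l$ and translation part in $\Q B_l$, induces an affine map $\theta_*:V_i\to V_l$. It also induces an equivariant map $\wt\theta[\gamma,v]=[\gamma\theta^{-1},\theta_*v]$. This map preserves $\xi$ and subtracts $\log\lambda(\theta)$ from $\eta$. In this way $g_\pm$ act on both $\wt V_i$, and the identity and the $\gamma_j$ give maps $\wt V_0\to\wt V_1$. By the choice of $B_0$ and $B_1$, the maps $\wt g_\pm$ commute with each other and with all these maps.

Form a space $\wt Z$ as follows. Start with $\wt V_1$, and for each $j$ add $\wt V_0\times[0,1]$ and $\wt V_1\times[1,2]$, with the identifications
\[
(p,0)\sim\wt{\mathrm{id}}(p),\qquad (p,1)\sim(\wt\gamma_jp,1),\qquad (p',2)\sim p'.
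\]
It is connected because the $\gamma_j$ generate $\Gamma$. The function $\xi$ extends to $\wt Z$. So does $\eta$, by the formula $\eta(p)-s\log\lambda_j$ on $\wt V_0\times[0,1]$. The maps $\wt g_\pm$ act on $\wt Z$.

Let $\wt Y$ be the quotient of $\wt Z\times[0,\infty)^2$ by
\[
(z,s_1+1,s_2)\sim(\wt g_+z,s_1,s_2),\qquad (z,s_1,s_2+1)\sim(\wt g_-z,s_1,s_2).
\]
Put $\xi(z,s_1,s_2)=\xi(z)$ and $\eta(z,s_1,s_2)=\eta(z)-s_1\log u-s_2\log w$. Then $D=(\xi,e^\eta)$ is equivariant. The quotient $Y=\wt Y/\Gamma$ is built from tori by finitely many mapping cylinders, so it is a compact Euclidean neighbourhood retract. Increasing $s_1$ lowers $\eta$, and increasing $s_2$ raises $\eta$. Neither changes $\xi$.

It remains to move $\xi$. We have $V_0\cong\Q(u,w)\otimes\R$. The factor given by the inclusion $\Q(u,w)\subset\R$ contains a vector $e_0$ with $\mathrm{ev}\,e_0=1$, on which the linear parts of $g_\pm$ act as the real scalars $u$ and $w$. The vector $e_j=\lambda_j^{-1}(d\gamma_{j*})e_0\in V_1$ has the same properties. Define a flow by
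\[
[\gamma,v]\mapsto[\gamma,\,v+\tau e/\lambda(\gamma)].
\]
Here $e=e_0$, except on the $j$th copy of $\wt V_1\times[1,2]$, where $e$ varies linearly from $e_j$ to $e_0$. This flow respects all the identifications and commutes with $\wt g_\pm$. On $\wt Y$ it preserves $\eta$ and adds $\tau$ to $\xi$.

To define $\Phi((x,y),p)$, first increase $s_1$ or $s_2$ until $\eta=\log y$, and then flow until $\xi=x$. This map is continuous and equivariant, so Corollary \ref{c.group} applies.
\end{proof}

\subsection{The homology of a realization}

Suppose now that a closed manifold $M$ realizes $\Gamma$. Its $\Gamma$-covering $\wt M$ is connected and has an equivariant submersion $(\xi,e^\eta)$ to $\HH$. Fix an invariant metric, an invariant triangulation, and a vertex $o$. The invariant vector fields $y\partial_x$ and $y\partial_y$ lift to invariant vector fields on $\wt M$, which are complete and bounded. We call their flows \emph{horizontal} and \emph{vertical}.

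Let $k$ be a field. The group ring $k[A]$ is a domain. We write its elements as polynomials with exponents in $A$.

\begin{lemma}\label{l.torsion}
$H_*(\wt M;k)$ is a torsion $k[A]$-module.
\end{lemma}

\begin{proof}
The vertical flow retracts $\wt M$ onto the level $L=\{\eta=0\}$. So let $z$ be a cycle in $L$. Below, $C$ denotes constants independent of a large parameter $R$.

Flow $z$ upward for time $\log R$, horizontally for time $1$, and downward for time $\log R$. We get a cycle $z_R$ in $L$, on which $\xi$ has been increased by $R$. Retract this homotopy vertically onto $L$. It shows that $z$ and $z_R$ are homologous in the part of $L$ within distance $C\log R$ of $o$.

Let $L_R$ be the smallest $A$-invariant subcomplex containing this part. Since $\Gamma/A=Q$ is abelian, $L_R$ has at most $N=(\log R)^C$ orbits of simplices under $A$. On $L_R$ the function $\eta$ is bounded, so each orbit has a representative on which $|\xi|\le C$. These representatives are bases over $k[A]$ for the chain groups. The entries of the boundary matrix $\partial$ have exponents in $[-C,C]$.

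Replace $z$ and $z_R$ by simplicial cycles in the smallest subcomplexes containing them. The coordinates of $z$ have exponents in $[-C,C]$, and those of $z_R$ have exponents in $[R-C,R+C]$.

Suppose that $z$ is not in the image of $\partial$ over the fraction field of $k[A]$. Take a maximal independent set of columns of $\partial$, adjoin $z$, and choose a nonzero maximal minor. Letting the last column vary gives a linear form $\ell$ which vanishes on boundaries and has $\ell(z)\ne0$. Its coefficients are minors of $\partial$, so their exponents lie in $[-CN,CN]$. We have $\ell(z)=\ell(z_R)$. But for large $R$ these two polynomials have disjoint sets of exponents, because $N/R\to0$. This is a contradiction, so a nonzero multiple of $z$ is a boundary.
\end{proof}

\subsection{Two valuations give an obstruction}

Let $F\subset\R$ be the field generated by the coefficients of the elements of $\Gamma$. It is finitely generated. In this subsection we assume that there are discrete valuations $v_1,v_2$ of $F$, with value group $\Z$, such that
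\begin{equation}\label{e.val}
\varepsilon\log q=c_1v_1(q)+c_2v_2(q)\quad\text{for all }q\in Q,
\end{equation}
where $\varepsilon=\pm1$ and $c_1,c_2\ge0$. Since $Q$ is not cyclic, both $c_i$ are positive and the $v_i$ are linearly independent on $Q$.

Let $\cT_i$ be the tree whose vertices of level $n$ are the balls $b+\{v_i\ge n\}$ in $F$. Let $e(\beta)$ be the edge leading to the ball $\beta$ from its parent. Let $\cT_i(\beta)$ be the subtree of balls contained in $\beta$.

The group $\Gamma$ acts on the contractible square complex $K=\cT_1\times\cT_2$. Give a vertex of levels $(n_1,n_2)$ the height $c_1n_1+c_2n_2$. By \eqref{e.val}, an element $\gamma$ adds $\varepsilon\log\lambda(\gamma)$ to heights. Let $K_r$ be the full subcomplex on the vertices of height at least $r$, and put
\[
\mathcal S=\varprojlim_{r\to+\infty}H_1(K_r;k)=\varprojlim_{r\to+\infty}H_2(K,K_r;k).
\]
This is a $k[A]$-module. An element of $\mathcal S$ is determined by its coefficients $s(\beta_1,\beta_2)$ on the squares $e(\beta_1)\times e(\beta_2)$. For each pair of levels only finitely many coefficients are nonzero. The cycle condition gives
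\begin{equation}\label{e.sum}
s(\beta_1,\beta_2)=\sum_{\beta\text{ a child of }\beta_1}s(\beta,\beta_2).
\end{equation}

\begin{lemma}\label{l.free}
For a suitable field $k$, the $k[A]$-module $\mathcal S$ is torsion free.
\end{lemma}

\begin{proof}
If one of the valuations vanishes on $\Z\setminus\{0\}$, call it $v_1$ and let $k$ be arbitrary. Otherwise let $k=\mathbb F_p$, where $p$ is the prime with $v_1(p)>0$.

Suppose that $fs=0$, with $f\in k[A]$ and $s\in\mathcal S$ both nonzero. Let $B\subset A$ be a finitely generated subgroup with $f\in k[B]$. Let $s_n$ be the restriction of $s$ to the squares of levels $(n,l)$. Choose $l$ and $m$ with $s_m\ne0$. By \eqref{e.sum}, $s_m$ is the push-forward of $s_n$ for every $n\ge m$. The stabilizer in $B$ of each square of levels $(n,l)$ is
\[
B_n=\{b\in B: v_1(b)\ge n,\ v_2(b)\ge l\}.
\]

In the first case, the groups $B\cap\{v_1\ge n\}$ form a decreasing sequence of direct summands of $B$, with zero intersection. So they vanish for large $n$. Then $s_n$ is a nonzero element of a free $k[B]$-module, and $fs_n\ne0$. This is a contradiction.

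In the second case, both residue characteristics are positive, so $B_m$ has finite index in $B$. Thus $k[B]$ is a domain which is finite over $k[B_m]$. Replacing $f$ by a nonzero multiple, we may assume $f\in k[B_m]$. Each $B_m/B_n$ is a finite $p$-group, so $k[B_m/B_n]$ is a local ring. For large $n$ the image of $f$ in this ring is nonzero. The restriction of $s_n$ to an orbit of $B_m$ is an element of this ring annihilated by $f$. So it is not a unit, and its coefficients sum to zero. Each such orbit lies over a single square of levels $(m,l)$. Hence $s_m=0$, again a contradiction.
\end{proof}

The cycle in the next proof is a commutator of two distant translations, of the kind used by Bieri and Strebel \cite{BS} to obstruct finite presentability.

\begin{lemma}\label{l.cycle}
If $M$ realizes $\Gamma$, there is a nonzero $k[A]$-linear map $H_1(\wt M;k)\to\mathcal S$.
\end{lemma}

\begin{proof}
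Since $K$ is contractible, there is an equivariant cellular map $\phi=(\phi_1,\phi_2):\wt M\to K$. We may assume that it sends $o$ to the pair of unit balls about $0$. By cocompactness, there is a constant $C_0$ such that $\phi$ maps
\[
\wt M_r=\{\varepsilon\eta\ge r+C_0\}
\]
into $K_r$ for all $r$. By the vertical flow, each inclusion $\wt M_r\subset\wt M$ is a homotopy equivalence. So $\phi$ induces a $k[A]$-linear map
\[
H_1(\wt M;k)=\varprojlim H_1(\wt M_r;k)\longrightarrow\mathcal S.
\]
We show that it is nonzero.

The $v_i$ are independent on $Q$. So there are $\gamma_1,\gamma_2\in\Gamma$ with $v_i(\lambda(\gamma_i))<0$ and $\varepsilon\log\lambda(\gamma_i)>0$. Then $v_2(\lambda(\gamma_1))>0$ and $v_1(\lambda(\gamma_2))>0$. Take a nonzero $a\in A$. Choose edge paths $p_1,p_2,p_a$ from $o$ to $\gamma_1o,\gamma_2o,ao$, and choose $r$ so that they lie in $\wt M_r$. Put $\beta_i=\{v_i\ge-n\}$, with $n>0$ so large that:
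\begin{itemize}
\item $\phi_2(p_1\cup p_a)\subset\cT_2(\beta_2)$ and $\gamma_1\beta_2\subset\beta_2$;
\item $\phi_1(p_2\cup p_a)\subset\cT_1(\beta_1)$ and $\gamma_2\beta_1\subset\beta_1$;
\item the square $\sigma=e(\beta_1)\times e(\beta_2)$ is not in $K_r$.
\end{itemize}
Let $a_i=\gamma_i^Na\gamma_i^{-N}\in A$, with $N$ so large that $a_i\beta_i\ne\beta_i$ for $i=1,2$. Note that $a_1\beta_2=\beta_2$ and $a_2\beta_1=\beta_1$. The chain
\[
\pi_i=(1-a_i)(1+\gamma_i+\dots+\gamma_i^{N-1})p_i+\gamma_i^Np_a
\]
has boundary $a_io-o$. Moreover $\phi_2(\pi_1)\subset\cT_2(\beta_2)$ and $\phi_1(\pi_2)\subset\cT_1(\beta_1)$. Since $A$ is abelian,
\[
z=(1-a_2)\pi_1-(1-a_1)\pi_2
\]
is a cycle. It lies in $\wt M_r$.

Let $\omega$ be the $1$-cochain on $K$ which is $1$ on the edges $\{\beta\}\times e(\beta_2)$ with $\beta\subset\beta_1$, and $0$ on all other edges. Its coboundary is $\pm1$ on $\sigma$ and $0$ on all other squares. So the coefficient of $\sigma$ in the image of $[z]$ is $\pm\omega(\phi z)$.

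The second coordinates of $\phi\pi_1$ and $a_2\phi\pi_1$ never cross $e(\beta_2)$. The first coordinate of $a_1\phi\pi_2$ never enters $\cT_1(\beta_1)$. So $\omega$ vanishes on these three chains. The first coordinate of $\phi\pi_2$ stays in $\cT_1(\beta_1)$, while the second goes from a ball inside $\beta_2$ to a ball outside it. Thus $\omega(\phi z)=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.affine}]
The sufficiency is Proposition \ref{p.suff}. Conversely, suppose that for some $\varepsilon=\pm1$ every algebraic integer $q\in Q$ satisfies $\varepsilon\log q\ge0$.

Write $F$ as a finite extension of $\Q(t_1,\dots,t_n)$, with the $t_i$ algebraically independent. On this subfield, consider the valuations given by the prime elements of $\Z[t_1,\dots,t_n]$, and also minus the total degree. Let $\mathcal V$ be the set of their extensions to $F$, normalized to have value group $\Z$. Only finitely many members of $\mathcal V$ are nonzero on $Q$.

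Suppose that $v(q)\ge0$ for all $v\in\mathcal V$. Then the coefficients of the minimal polynomial of $q$ over $\Q(t_1,\dots,t_n)$ lie in $\Z[t_1,\dots,t_n]$ and have degree at most zero. So $q$ is an algebraic integer. Therefore $\varepsilon\log$ is nonnegative on the rational polyhedral cone of $Q\otimes\R$ defined by the inequalities $v\ge0$. By Farkas' lemma, it is a nonnegative combination of members of $\mathcal V$. Since $Q$ has rank two, two of them suffice, by Carath\'eodory's theorem. This is \eqref{e.val}.

If $M$ realized $\Gamma$, Lemmas \ref{l.torsion}, \ref{l.free} and \ref{l.cycle} would give a nonzero map from a torsion module to a torsion free module. So $\Gamma$ is not realizable.
\end{proof}

\section{Proof of Corollary \ref{c.example}}

Let $\Gamma=\Z[1/6]\rtimes\langle2,3\rangle$. It is dense in $\GA$, so its pseudogroup is minimal. The algebraic integers in $\langle2,3\rangle$ are positive integers, so Theorem \ref{t.affine} shows that $\Gamma$ is not realizable. It remains to check compact generation.

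We use the following observation. Suppose that two points of an open interval of length $2\ell$ differ by a sum of terms of absolute value less than $\ell$. Then the terms can be ordered so that all partial sums stay in the interval. Indeed, one steps towards the midpoint as long as terms of both signs remain.

Let $U=\{(x,y):1/4<y<4,\ |x|<4y\}$. Let $S$ consist of the germs, with source and target in $U$, of the identity, the three generators and their inverses. Fix $t=(x,y)\in\HH$, and write $\gamma^{-1}(z)=\delta z+p$. Then $\gamma$ is a vertex of $R_t(S)$ exactly when
\[
y/4<\delta<4y\qquad\text{and}\qquad|p-x|<4y .
\]
Call such values of $\delta$ admissible. An edge either multiplies $\delta$ by $2^{\pm1}$ or $3^{\pm1}$, or adds $\pm\delta$ to $p$. By the observation, applied to $\log\delta$, we can pass between any two admissible values while keeping $p$ fixed.

For large $m$ there are admissible values $2^{-m}3^b$ and $2^a3^{-m}$ with $a,b\ge0$. They generate $6^{-m}\Z$. So the difference of any two values of $p$ is a sum of terms $\pm\delta$ with $\delta$ admissible. By the observation again, we can pass between any two allowed values of $p$. Hence $R_t(S)$, which is nonempty by density, is connected. \qed

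\end{document}
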